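# Rateless rounds determine the interactive capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest rate at which an alternating two-party protocol can be simulated over a discrete memoryless channel is studied. A strategy made of rateless rounds and control messages of vanishing rate is shown to be optimal. This yields a mutual information formula for the interactive capacity whose $w$-letter version is accurate to $O(\log^4w/w)$, so the capacity is computable. It is strictly smaller than a positive Shannon capacity unless the latter is attained by a noiseless bit. For the binary symmetric channel the two differ at every crossover probability $0<\varepsilon<1/2$, even with noiseless feedback. Without feedback, the interactive capacity of this channel is $1-\sqrt{2\varepsilon}+o(\sqrt\varepsilon)$.

## I. Introduction

Much of the traffic in a distributed system is conversation: what one party says next depends on what it has just heard. Block codes do not apply directly, because the bits that would fill a block are unknown until the earlier ones have arrived. The *interactive capacity* of a channel is the largest number of conversation bits that can be reproduced reliably per channel use. It is at most the Shannon capacity $C$. Two questions organize the work on this subject. First, is there a formula from which the interactive capacity of a given channel can be calculated? Second, on which channels is it strictly smaller than $C$?

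Schulman [2] proved that a positive rate is achievable and raised the second question. Ben-Yishai, Kim, Ordentlich and Shayevitz [3] gave an explicit rate. For *alternating* protocols, in which the parties take turns sending one bit, they achieve about $0.06\,C$ on every binary-input symmetric channel. Aggarwal and Mukherjee [4] gave further bounds and noted that the first question is open.

The known separations concern clean channels. For the binary symmetric channel (BSC) with crossover probability $\varepsilon\to0$, Kol and Raz [5] proved the upper bound $1-\Omega(\sqrt{h(\varepsilon)})$ using protocols that do not alternate. Efremenko et al. [6] showed that arbitrary speaking orders keep the rate below a constant smaller than one. For alternating protocols, Haeupler [7] achieved $1-O(\sqrt\varepsilon)$ and conjectured that this order is optimal. Gelles and Haeupler [8] treated small noise with feedback or erasures. Whether there is any gap at a general fixed noise level is asked in [3] and [9], where it is described as open even for the BSC.

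This paper answers both questions for alternating protocols and every discrete memoryless channel (DMC), in the usual model where access to the channel is scheduled in advance. It also finds the exact constant in the small-noise expansion for the BSC. Table I compares the results.

| | protocols simulated | channel | result |
|---|---|---|---|
| Kol and Raz [5] | predetermined order | BSC, $\varepsilon\to0$ | at most $1-\Omega(\sqrt{h(\varepsilon)})$ |
| Haeupler [7] | alternating | BSC, $\varepsilon\to0$ | at least $1-O(\sqrt\varepsilon)$ |
| Ben-Yishai et al. [3] | alternating | binary-input symmetric | at least $0.06\,C$ |
| This paper | alternating | every DMC | computable formula; all cases of equality with $C$ |
| This paper | alternating | BSC, $\varepsilon\to0$ | $1-\sqrt{2\varepsilon}+o(\sqrt\varepsilon)$ |

*Table I. Results on the interactive capacity and their assumptions.*

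A related idea appears in the work of Eswaran, Sarwate, Sahai and Gastpar [1] on one-way communication with an unknown state sequence. They do not fix the rate of a round beforehand. A round ends when the accumulated information crosses a threshold, and messages of vanishing rate suffice to announce this.

Our strategy is in the same spirit, and our converse has a similar stopping rule. In our strategy, each round advances the conversation by however much information the channel happened to deliver, and a short control exchange settles the amount. In our converse, a genie cuts an arbitrary strategy into such rounds by revealing the conversation until two information thresholds are crossed.

Several tools are borrowed. Rateless codes were used in interactive coding by Haeupler and Velingker [10]. Revealing parts of a random protocol tree and splitting information between subtrees follows Kol and Raz [5]. Correcting two guessed paths at their first disagreement is from Barak et al. [11]. Lemma 7 uses the cut-and-paste identity of [12] and an inequality of Lin [13]. The small-noise code is a rewinding scheme in the style of [2], with Hamming syndromes as in [3].

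Section II gives two examples. Section III contains the model, the results and the strategy. The proofs are in Section IV, with three calculations deferred to the Appendix.

## II. Motivating Examples

### A. Binary symmetric channels

Suppose the parties converse without coding and check one parity bit after every $r$ bits. Everything said between an error and the next check is wasted, so they lose about $1/r+\varepsilon r/2$ per channel use. The best $r$ gives $\sqrt{2\varepsilon}$. This calculation ignores the cost of reporting errors and does not exclude better codes. It also says nothing when $\varepsilon$ is large.

### B. Binary erasure channels

Suppose both parties see which symbols were erased, and may decide who speaks on that basis. Repeating each bit until it arrives then achieves the Shannon capacity. So noise alone does not force a gap. A proof of separation must distinguish errors from erasures, or use the fact that the speakers are scheduled in advance.

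## III. The channel model and coding strategy

### A. Notation

Logarithms have base 2, $h$ is the binary entropy function, and $u^j$ is the length-$j$ prefix of $u$. We use the following standard facts:

- Total variation distance is at most $\sqrt{D(P\|Q)}$ (Pinsker).
- $\mathbb E_Pg\le D(P\|Q)+\log\mathbb E_Q2^g$ (change of measure).
- $4p(1-p)\le h(p)\le2\sqrt{p(1-p)}$, and the first inequality is strict unless $p\in\{0,\frac12,1\}$.

### B. Channel model and coding

An alternating protocol of length $n$ is a binary tree of depth $n$. Its nodes are binary strings $v$, with depth $|v|$. Alice owns the internal nodes of even depth and Bob owns those of odd depth. Alice's input $X$ selects a child at each of her nodes, and Bob's input $Y$ does the same at his. Following the selections from the root gives the *path* $Z\in\{0,1\}^n$. An input is *consistent* with $v$ if it points toward $v$ at all of its owner's nodes strictly above $v$.

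The channel $W$ has finite input and output alphabets $\mathcal S$ and $\mathcal O$, and Shannon capacity $C>0$. Put $\kappa=\log(|\mathcal S||\mathcal O|)$. An *$N$-slot strategy* assigns each slot in advance to one speaker. The speaker chooses a symbol from its input, the symbols it has received, and common randomness. The other party receives the output of $W$. At the end both parties estimate $Z$, and an error occurs if either is wrong.

A rate $R$ is achievable if there are $N$-slot strategies for depth $\lceil RN\rceil$ whose worst-case error probability tends to zero. The supremum of such rates is $C_I$.

In the *feedback model*, both parties see every channel output, and the speaker may be chosen from past outputs. Its capacity is $C_I^{\rm fb}\ge C_I$.

In converse arguments the inputs are independent and uniform. By averaging we may then fix all other randomness of the parties.

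### C. Mutual information definitions

The *record* $F$ of a run lists all channel inputs and outputs. Define
$$I_w=\max I(Z;F),$$
where the inputs are uniform on the tree of depth $w^2$, and the maximum is over the finitely many deterministic $w$-slot strategies. Clearly $I_w\le\kappa w$.

The likelihood of a record is a function of $X$ times a function of $Y$. So $X$ and $Y$ are independent given $F$. Moreover, the posterior law of each input depends only on what its owner sent and received.

For any product law of $(X,Y)$, we use the following quantities.

- $\alpha(v)$ and $\beta(v)$ are the probabilities that $X$ and $Y$ are consistent with $v$. The path visits $v$ with probability $P(v)=\alpha(v)\beta(v)$.
- $p(v)$ is the probability that the owner of $v$ selects child 1, given that its input is consistent with $v$.
- $d_A(v)$ is the divergence from uniform of $X$ restricted to the subtree at $v$, given consistency with $v$. The *mass* of $v$ is $M_A(v)=\alpha(v)d_A(v)$. Define $d_B,M_B$ likewise, and let $d(v)=d_A(v)+d_B(v)$.
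- $\Phi(v)$ is the divergence from uniform of the rest of the path, given that it visits $v$.

The argument $v$ is omitted at the root. Terms of probability zero are ignored.

### D. Main results

**Theorem 1.** There are constants $c,w_0$, computable from $W$, such that for all $w\ge w_0$,
$$\frac{I_w-c\log^4w}{w}\le C_I\le\frac{I_w+c\log w}{w}.$$
Thus $C_I=\lim I_w/w$, and it can be computed to any prescribed accuracy.

Two channel inputs form an *erasure pair of capacity $c'$* if every output either has equal probability under both or is impossible under one, and the outputs of the first kind have total probability $1-c'$.

**Theorem 2.**

(a) $C_I=C$ if and only if $C=1$ and two channel inputs have disjoint sets of possible outputs.

(b) $C_I^{\rm fb}=C$ if and only if $W$ has an erasure pair of capacity $C$.

(c) For the BSC with $0<\varepsilon<1/2$,
$$\frac{C_I^{\rm fb}}{C}\le1-\frac{\Delta^2}{400K},\qquad\text{where}\quad \Delta=1-\frac{C}{(1-2\varepsilon)^2}>0,\quad K=\frac{1-2\varepsilon}{C}\log\frac{1-\varepsilon}{\varepsilon}.$$

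**Theorem 3.** For the BSC, as $\varepsilon\to0$,
$$C_I=1-\sqrt{2\varepsilon}+O\big(\varepsilon^{7/12}\log(1/\varepsilon)\big).$$

*Binary symmetric channels, revisited.* The calculation of Section II-A gives the right constant. At the other extreme, $\Delta\to1-1/(2\ln2)$ and $K\to4$ as $\varepsilon\to1/2$. So the ratio $C_I/C$ stays bounded away from one even as the capacity vanishes.

*Binary erasure channels, revisited.* The scheme of Section II-B accounts for every case of equality with feedback. With scheduled speakers, every erasure probability in $(0,1)$ gives $C_I<C$.

### E. Proposed coding strategy: rateless rounds

Fix $w$ and $N$ with $w^8\le N\le w^{64}$, and let $k=\lceil6\log w\rceil$. Extend the protocol tree downward arbitrarily. Each round starts at an agreed node of even depth and works on the subtree of depth $w^2$ below it.

*1) Randomization.* Using common randomness, the parties swap the names of the two children of each node independently with probability $1/2$. The renamed inputs are uniform and independent of the past.

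*2) Transmission.* They run a strategy attaining $I_w$. Alice then computes the posterior masses $M_A$, and Bob computes $M_B$.

*3) Control.* The following is repeated $2k$ times.

- Alice guesses a path from the current node to a leaf of the subtree. She follows her input at her own nodes, and takes the child of larger $M_A$ at Bob's nodes. Bob guesses in the same way using $M_B$. Ties go to child 0.
- They find the first node at which the guesses separate. The child selected by its owner becomes the current node. If the guesses agree, their common leaf becomes the current node.

The separation is found by binary search with $O(\log w)$ comparisons of prefixes. A comparison uses $\lceil2\log N\rceil$ random parities from Alice and a one-bit reply. Each control bit is repeated $O(\log N)$ times, using two distinct rows of $W$, so that it is wrong with probability at most $N^{-2}$. With padding, control takes $O(\log^4w)$ slots in a fixed order.

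*4) Termination.* The next round starts at the current node, or at its parent if its depth is odd.

## IV. Analysis

### A. Preliminaries: product laws on a tree

In this subsection $(X,Y)$ has an arbitrary product law on a tree of depth $n$, and either party may own the root. A *stopping node* is the first node of $Z$ in a given set, or the leaf $Z$ if there is none.

**Lemma 1 (Splitting).** At every internal node,
$$M_A(v)\ge M_A(v0)+M_A(v1)+\mathbf 1\{\text{Alice owns }v\}\,\alpha(v)\big(1-h(p(v))\big),\tag{1}$$
and likewise for Bob. Also $\Phi\le d$ and $H(Z)=H(Z|X)+H(Z|Y)$. For every stopping node $V$ and every $j\ge0$,
$$\sum_{|v|\ge j}P(v)\big(1-h(p(v))\big)\le\mathbb E(|V|-j)^++\mathbb E\Phi(V),\tag{2}$$
and for $j=0$ the left side equals $\Phi$.

*Proof.* At Bob's nodes, (1) is superadditivity of divergence from a product measure. At Alice's nodes, apply the chain rule to her selection and discard the subtree she does not select. Data processing gives $\Phi\le d$.

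Given $X$, a consistent leaf $z$ has probability $\beta(z)$. So $H(Z|X)=-\mathbb E\log\beta(Z)$, and the entropy identity follows by adding the same formula for $Y$.

The chain rule gives the expression for $\Phi$. In (2), each visited node above $V$ contributes at most 1, and the remaining nodes contribute at most $\mathbb E\Phi(V)$. ∎

By (1), the masses $M_A$ on an antichain sum to at most $d_A$. The same bound holds for the sum of $\alpha(v)(1-h(p(v)))$ over all of Alice's nodes.

**Lemma 2 (One-sided knowledge).** $\Phi\le3+\log(1+d)+2n\sqrt{\min(d_A,d_B)}$.

*Proof.* Suppose $d_A\le d_B$. Alice's nodes contribute at most $\min(n,d_A)\le n\sqrt{d_A}$ to $\Phi$. Consider the level of Bob's nodes that has $j$ of Alice's levels above it. Its contribution is the mean over $X$ of
$$\sum_v\mathbf 1\{X\text{ consistent with }v\}\,\beta(v)\big(1-h(p(v))\big)\in[0,1].$$
For uniform $X$ this mean is at most $\min(1,2^{-j}d_B)$. Pinsker's inequality adds at most $\sqrt{d_A}$. Now sum over $j$. ∎

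**Lemma 3 (Threshold rule).** Let $0<\theta\le1/2$. Let $V$ be the stopping node for the set $\{\alpha<\theta,\ \beta<\theta\}$, and let $V^-$ be the last node of $Z$ with $\alpha\ge\theta$ and $\beta\ge\theta$. With $b=\log(1/\theta)+\theta d$,
$$\mathbb Ed(V)\le\theta d,\qquad \mathbb E(|V|-|V^-|)=O(b),\qquad \mathbb E|V^-|\le\Phi+O(b).$$

*Proof.* The values of $V$ form an antichain, $d$ vanishes at leaves, and $P(v)d(v)=\beta(v)M_A(v)+\alpha(v)M_B(v)$. This gives the first claim.

Both $\alpha$ and $\beta$ are nonincreasing along a path. So the nodes strictly between $V^-$ and $V$ either all have $\alpha\ge\theta>\beta$, or all have $\beta\ge\theta>\alpha$. Consider Alice's nodes of the first kind. Each one with $p\in[1/3,2/3]$ multiplies $\alpha$ by at most $2/3$, so a path contains $O(\log(1/\theta))$ of these. The others have $1-h(p)\ge1/13$, so by (1) their expected number is at most $13\theta d_A$. Owners alternate and the second kind is symmetric, which proves the second claim.

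At most $\theta^{-2}$ nodes of each depth have $\alpha,\beta\ge\theta$. If the leaf were uniform, we would therefore have
$$\mathbb E\,2^{(1-\theta)|V^-|}\le\sum_{\ell\ge0}\theta^{-2}2^{-\theta\ell}\le2\theta^{-3}.$$
A change of measure gives $(1-\theta)\mathbb E|V^-|\le\Phi+\log(2\theta^{-3})$. The third claim follows because $\Phi\le d$. ∎

### B. Rateless coding

**Lemma 4 (Progress of the strategy).** For large $w$, the strategy of Section III-E reproduces a path of depth $N\big(I_w-O(\log^4w)\big)/w$ with error probability at most $3/N$.

*Proof.* All control bits and comparisons are correct except with probability $2/N$. So it suffices to analyze ideal control.

Condition on the record of one round. A common prefix of the two guesses is consistent with both inputs, so the current node always lies on $Z$. Let $k_A(v)$ count Bob's nodes above $v$ at which the path to $v$ departs from Alice's guessing rule. Define $k_B(v)$ likewise. Control ends at the stopping node $V$ for the set $\{k_A+k_B=2k\}$.

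Fix $Y$ and consider the nodes consistent with it. By (1), $2^{k_A}M_A$ does not increase on leaving one of Bob's nodes, because a wrong guess leads to the lighter child. At one of Alice's nodes it is at least the sum of its values at the two children. Summing over the values of $V$ and averaging over $Y$ gives
$$\mathbb E\big[2^{k_A(V)}d_A(V)\big]\le d_A.$$
The same holds for Bob. Either $V$ is a leaf or one of the two counts is at least $k$. Hence $\mathbb E\min(d_A(V),d_B(V))\le2^{-k}d$. Also $\mathbb Ed(V)\le d$.

Now average over the record, for which $\mathbb Ed=I(X,Y;F)\le\kappa w$. By (2), Lemma 2 and Jensen's inequality,
$$I_w\le\mathbb E|V|+3+\log(1+\kappa w)+2w^2\sqrt{2^{-k}\kappa w}=\mathbb E|V|+O(\log w).$$

The advances in different rounds are therefore i.i.d., lie in $[0,w^2]$, and have mean at least $I_w-O(\log w)$. There are $\lfloor N/(w+O(\log^4w))\rfloor\ge w^7/2$ rounds. By Hoeffding's inequality, the average advance falls more than 1 below its mean with probability at most $e^{-w^3}\le1/N$. ∎

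### C. Cutting an arbitrary strategy into rounds

**Lemma 5 (Genie).** Suppose a deterministic $N$-slot strategy has error probability $P_e$ on uniform inputs of depth $n$. Divide time into $\lceil N/w\rceil$ windows of at most $w$ slots, and suppose both parties speak in $N'$ of them. For large $w$,
$$n(1-2P_e)\le N'I_w+\lceil N/w\rceil\,O(\log w).$$

*Proof.* **One window with uniform inputs.** We claim that $I(Z;F)\le I_w+1$ for a tree of any depth, with either owner at the root, even if the parties use private randomness.

Put $\ell=\lfloor w^2/2\rfloor$. Given $F=f$, the posterior density of the inputs is at most $1/\Pr(f)$. So $d\le\log(1/\Pr(f))$, and at depth $w^2$ both $\alpha$ and $\beta$ are at most $\min(1,2^{-\ell}/\Pr(f))$. Bounding this minimum by a square root and using Lemma 1,
$$I(Z;F|Z^{w^2})\le\mathbb E\,d(Z^{w^2})\le2^{-\ell/2}\sum_f\sqrt{\Pr(f)}\log\frac1{\Pr(f)}\le2^{1+\kappa w-\ell/2}\le1.$$
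Conditioning on the private randomness and on the inputs below depth $w^2$ can only increase $I(Z^{w^2};F)$. So this quantity is at most $I_w$, after exchanging the parties' names if necessary. Shallower trees can be extended. This proves the claim.

If only one party speaks, the other's input remains uniform. Lemma 2 then gives $I(Z;F)=O(\log w)$.

**The genie.** Let $V_0$ be the root. After window $r$, reveal its record. Apply Lemma 3 with $\theta=w^{-3}$ to the posterior on the subtree at $V_{r-1}$, and reveal the stopping node $V_r$. The event $V_r=v$ says that both inputs are consistent with $v$. So the inputs remain independent given the revealed history $\mathcal H_r$.

Let $g_r$ be their divergence from uniform on the subtree at $V_r$. Revealing a record raises the expected divergence by at most $\kappa w$. Thus $\mathbb Eg_r\le\theta(\mathbb Eg_{r-1}+\kappa w)$, and so $\mathbb Eg_r\le2\kappa/w^2$. Lemma 3 now gives
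$$\mathbb E(|V_r|-|V_{r-1}|)\le I(Z;F_r|\mathcal H_{r-1})+O(\log w).$$

Given $\mathcal H_{r-1}$, replace the law of each subtree input by the uniform law. Keep the conditional law of the rest of that input, choosing it arbitrarily where undefined. The rest then acts as private randomness. The replacement has total variation distance $\tau\le\sqrt{g_{r-1}}$.

Two laws at distance $\tau$ share a mixture component of weight $1-\tau$. So each of $H(F_r)$ and $H(F_r|Z)$ changes by at most $\tau\kappa w+1$, which has mean $O(1)$. The bounds for uniform inputs therefore apply to every window up to $O(1)$.

**The end of the block.** Let $V,\mathcal H,g$ be the final values. Lemma 1 and Fano's inequality give
$$n-\mathbb E|V|-\mathbb Eg\le H(Z|\mathcal H)=H(Z|\mathcal H,X)+H(Z|\mathcal H,Y)\le2+2nP_e.\tag{3}$$
Summing the advances proves the lemma. ∎

### D. Proof of Theorem 1

The upper bound is Lemma 5 with $N\to\infty$.

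For the lower bound, write $a_w=I_w/w$ and $w_j=w^{8^j}$. Run the strategy of Lemma 4 with parameter $w_j$ and $N=w_{j+1}$ on uniform inputs, and fix a good value of its common randomness. As in (3), its record leaves only $O(1)$ entropy in the reproduced path. That path has depth at most $\kappa N\le N^2$. Hence
$$a_{w_{j+1}}\ge a_{w_j}-O(\log^4w_j/w_j).$$
Summing gives $a_{w_j}\ge a_w-O(\log^4w/w)$ for all $j$. Every large $N$ lies in some interval $[w_j^8,w_j^{64}]$, and Lemma 4 finishes the proof. All constants depend explicitly on $\kappa$ and the repetition factor. ∎

In particular, the constants are uniform over BSCs with $\varepsilon\le1/4$.

### E. Where information is gained

Take a deterministic strategy in the feedback model. The inputs are independent given the outputs $O^t$, and a subscript $t$ refers to this posterior. Define the total loss
$$L=NC-I(Z;O^N)\ge0.$$
As in (3), $H(Z|O^N)\le2+2nP_e$. In particular $C_I^{\rm fb}\le C$.

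For a function $\psi$ on $[0,1]$, define the *gain*
$$G_t^\psi(v)=\psi(p_{t-1}(v))-\mathbb E\big[\psi(p_t(v))\,\big|\,O^{t-1},\ \text{the owner's input is consistent with }v\big].$$
It is zero unless the owner of $v$ speaks, and it is nonnegative for concave $\psi$. The conditional expected decrease of $P_t(v)\psi(p_t(v))$ in slot $t$ is $P_{t-1}(v)G_t^\psi(v)$. Therefore
$$\mathbb E\sum_{t,v}P_{t-1}(v)G^\psi_t(v)=n\psi(\tfrac12)-\mathbb E\sum_vP_N(v)\psi(p_N(v)).\tag{4}$$
For $\psi=h$, the right side is $I(Z;O^N)$.

Fix $0<\eta\le0.1$. The nodes with $P_{t-1}(v)\ge1-\eta$ form a chain. Call its last node the *tip* $v_t$. Gains at a leaf are zero. The next lemma says that if the loss is small, almost all information is gained at the tip.

**Lemma 6 (Concentration at the tip).**
$$\mathbb E\sum_t\sum_{v\ne v_t}P_{t-1}(v)G_t^h(v)\le8L/\eta+N\omega,$$
where $\omega=h(\eta)+\eta\log|\mathcal O|$. For the BSC one may take $\omega=\eta KC$.

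*Proof.* The nodes above the tip contribute the mutual information between $O_t$ and the place, if any, where $Z$ leaves the chain before the tip. It leaves with probability at most $\eta$, so this information is at most $h(\eta)+\eta\log|\mathcal O|$. For the BSC, any two mixtures of rows have divergence at most $KC$. Comparing with the output law given that $Z$ does not leave yields $\eta KC$.

It remains to treat nodes with $P<1-\eta$. Of the two numbers $\alpha(v)$ and $\beta(v)$, let $\gamma(v)$ be the one belonging to the owner of $v$, and let $\gamma'(v)$ be the other. Put
$$\Gamma_t(v)=\gamma_t(v)\big(1-\gamma'_t(v)\big)\big(1-h(p_t(v))\big).$$
When the owner speaks, $\gamma'$ is unchanged. When the other party speaks, $\gamma$ and $p$ are unchanged and $\gamma'$ is a martingale. So $\Gamma_t(v)$ is a submartingale starting at zero, with drift $\gamma_{t-1}(1-\gamma'_{t-1})G^h_t(v)$. By Lemma 1,
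$$\sum_v\mathbb E\Gamma_N(v)\le I(X,Y;O^N)-I(Z;O^N)\le L.$$

If $\gamma'(v)\le1-\eta/2$, then $P(v)\le(2/\eta)\gamma(v)(1-\gamma'(v))$. These terms contribute at most $2L/\eta$.

Otherwise $\gamma'(v)>1-\eta/2$, and $P(v)<1-\eta$ forces $\gamma(v)<1-\eta/2$. Let $u$ be the parent of $v$. Then $\gamma'(u)=\gamma(v)$. Moreover, $\gamma(u)$ and the conditional probability of moving from $u$ to $v$ both exceed $1-\eta/2$, since their product is $\gamma'(v)$. Hence
$$\Gamma(u)\ge(1-\eta/2)(\eta/2)(1-h(\eta/2))\ge\eta/3.$$
By Doob's inequality, the probability that this ever happens is at most $3\,\mathbb E\Gamma_N(u)/\eta$. From the first such time onward, the expected total of $P_{t-1}(v)G_t^h(v)$ is at most 1, because it is the expected decrease of $P(v)h(p(v))$. Each parent has two children, so these terms contribute at most $6L/\eta$. ∎

### F. Proof of Theorem 2

**Part (c).** Suppose the rate $(1-\delta)C$ is achievable. Then $L/N\to\delta C$. Put
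$$\zeta=1-\frac1{NC}\,\mathbb E\sum_tG_t^h(v_t)\ge0.$$
By (4) and Lemma 6, $\zeta\le\delta+8\delta/\eta+\eta K+o(1)$.

Next apply (4) to $q(p)=4p(1-p)$ and keep only the tips. Lemma 8 in the Appendix gives
$$n\ge(1-\eta)\,\mathbb E\sum_tG^q_t(v_t)\ge N(1-2\varepsilon)^2(1-\eta)(1-3\zeta).$$
Since $n/N\le C+o(1)$ and $K\ge1$, we obtain in the limit
$$\Delta\le\eta+3(\delta+8\delta/\eta+\eta K)\le4\eta K+25\delta/\eta.$$
Take $\eta=\Delta/(8K)$, which is allowed because $\Delta\le1-1/(2\ln2)<0.28$. Then $\delta\ge\Delta^2/(400K)$.

**Part (b).** An erasure pair of capacity $C$ achieves $C$ as in Section II-B. Conversely, suppose there are strategies with $n/N\to C$ and $P_e\to0$. Then $L=o(N)$. Let $\eta\to0$ slowly enough that the bound in Lemma 6 is $o(N)$.

The *move* in slot $t$ is the triple $(p,R_0,R_1)$. Here $p=p_{t-1}(v_t)$, and $R_b$ is the law of $O_t$ given $O^{t-1}$ and that $Z$ visits child $b$ of the tip. At a leaf take $p=0$, and choose undefined laws arbitrarily. Each $R_b$ is a mixture of rows of $W$, so the moves lie in a compact set. For continuous $\psi$, the gain $G^\psi$ at the tip is a continuous function of the move. Along a subsequence, the law of the move in a uniformly chosen slot converges to some law $\pi$.

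Every move has $G^h\le C$. By (4) and Lemma 6, equality holds $\pi$-almost surely. Equality forces the channel input and output to be independent given the bit, so $R_0$ and $R_1$ are rows of $W$. It also forces $p$ to be the unique capacity-achieving prior for those two rows. Thus $\pi$ has finite support, and each move in it satisfies
$$D(R_0\|R)=D(R_1\|R),\qquad R=(1-p)R_0+pR_1.\tag{5}$$

Let $\psi$ be smooth with compact support in $(0,1)$. For some $\Lambda$, both functions $\Lambda h\pm\psi$ are concave. So $|G^\psi|\le\Lambda G^h$ and $|\psi|\le\Lambda h$. Dividing (4) by $N$ and using Lemma 6 gives
$$\int G^\psi\,d\pi=C\psi(\tfrac12).$$
Apply this to nonnegative $\psi$ that vanish at $1/2$ and at the priors occurring in $\pi$. It follows that every possible posterior of the bit after a move in $\pi$ is $0$, $1$, $1/2$ or one of those priors.

Choose a move in the support whose prior is farthest from $1/2$, and name the bit so that $p\ge1/2$. All its posteriors lie in $[0,p]\cup\{1\}$. If $p>1/2$, Lemma 9 contradicts (5). So all priors equal $1/2$, and all posteriors lie in $\{0,\frac12,1\}$. Every move in the support is therefore an erasure pair, and its capacity is $G^h=C$.

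**Part (a).** Sufficiency is immediate. If $C_I=C$, the preceding argument applies to strategies with scheduled speakers. It remains to exclude $C<1$.

Suppose $C<1$, and suppose the speaker changes between slots $t$ and $t+1$ for a fraction of $t$ bounded away from zero. Pick such a $t$ uniformly. With probability $1-o(1)$, the moves in both slots are within $o(1)$ of the support of $\pi$. In particular, each speaker owns the tip of its slot.

With probability $1-C-o(1)$, the output in slot $t$ is an erasure for the corresponding pair. Both children of $v_t$ then still have posterior probability $1/2+o(1)$. The same is true of the children of $v_{t+1}$. Only one node can have this property, so $v_{t+1}=v_t$. This contradicts the change of speaker.

Hence there are only $o(N)$ changes of speaker. For each fixed $w$, Lemma 5 applies with $N'=o(N)$ and gives $C=O(\log w/w)$. This contradicts $C>0$. ∎

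### G. The cost of a single error

Consider a deterministic $w$-slot strategy on the BSC, with uniform inputs of depth $n=w^2$. Let $U\in\{0,1\}^w$ list the bits that Alice sends or receives. Under the noise pattern $e$, Bob's list is $U\oplus e$. Write $J(e)\le w$ for $I(Z;U)$ under this pattern, and let $e_i$ be a single error in slot $i$.

**Lemma 7 (Redundancy and delay).** Let $\rho=w-J(0)$ and $\rho'=\rho+\log w$. For each integer $m$ with $\log w\le m\le w$,
$$\sum_{i=1}^w\big(w-J(e_i)\big)\ge\frac{w^2}{2(\rho+1)}-O\Big(w^2\sqrt{\rho'/m}+wm\Big).$$

*Proof.* In this proof $Q_0$ and $H$ refer to the noiseless run, and $Q_i$ refers to the run with noise $e_i$. Put $r_t=1-H(U_t|U^{t-1})$. Then $\rho=\sum_tr_t+H(U|Z)$.

**Tracking.** Apply (2) and Lemma 3, with $\theta=1/w$, to the posterior given $U^j$. The node $V^-$ has posterior probability at least $\theta^2$, so $|V^-|\le-\log Q_0(U^j)+2\log w$. Jensen's inequality gives $\mathbb E(-\log Q_0(U^j)-j)^+\le1$. Hence $I(Z;U^j|Z^j)=O(\log w)$, and
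$$H(U^j|Z^j)=O(\rho').\tag{6}$$

**Overlap.** Fix $i\le j$. For $u\in\{0,1\}^j$, let $\bar u$ be $u$ with bit $i$ flipped. Let $A_u$ and $B_u$ be the sets of inputs of Alice and Bob that are compatible with the list $u$. The event $U^j=u$ is $A_u\times B_u$ without noise, and $A_u\times B_{\bar u}$ under $e_i$. Therefore
$$\nu(u):=\sqrt{Q_0(u)Q_0(\bar u)}=\sqrt{Q_i(u)Q_i(\bar u)}.\tag{7}$$
For any two laws $P_1,P_2$, the bound $h(p)\le2\sqrt{p(1-p)}$ gives
$$\sum\sqrt{P_1P_2}\ge1-H\Big(\frac{P_1+P_2}2\Big)+\frac{H(P_1)+H(P_2)}2.$$
Apply this to the law of $(U_i,\dots,U_j)$ given $U^{i-1}$ and to its flipped version. The result is
$$\sum_u\nu(u)\ge(1-r_i-\dots-r_j)^+.\tag{8}$$

**Separation of paths.** Extend $\nu$ by drawing independent leaves $z\sim Q_0(\cdot|u)$ and $z'\sim Q_0(\cdot|\bar u)$. Divide the slots into blocks of length $m$, and let $t$ be the last slot of the block containing $i$. Then
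$$\nu(z^t=z'^t)\le\sum_{u,\,|v|=t}\sqrt{Q_0(u,v)Q_0(\bar u,v)}\le\sqrt{H(U_i|U^{i-1},Z^t)}=:\xi_i.$$
For the second step, sum out the bits after $i$ by Cauchy–Schwarz, and use $4p(1-p)\le h(p)$. By (6), the squares $\xi_i^2$ sum to $O(\rho')$ in each block. So $\sum_i\xi_i=O(w\sqrt{\rho'/m})$.

**Wasted slots.** Let $\iota_j=\log(2^nQ_i(Z|U^j))$, and put $g=-\log Q_0(u|z)$ and $g'=-\log Q_0(\bar u|z')$.

When $\nu(u)>0$, the inputs under $Q_i(\cdot|u)$ can be generated as follows. Draw $z$ and $z'$ as above. Then draw $X$ uniformly from the inputs in $A_u$ consistent with $z$, and $Y$ uniformly from those in $B_{\bar u}$ consistent with $z'$. Lemma 10 applies with divergence at most $g+g'$.

If $z^t\ne z'^t$, the two leaves have a common prefix shorter than $i+m$. So by Markov's inequality, the conditional probability that $\iota_j>i+2m$ is at most
$$b=\mathbf 1\{z^t=z'^t\}+\min(1,3g/m)+\min(1,3g'/m)+c_0/m.$$
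The mean of $(1-b)^+$ given $u$ is unchanged when $u$ and $\bar u$ are exchanged. Pairing them and using (7) gives
$$Q_i(\iota_j\le i+2m)\ge\int(1-b)\,d\nu.$$
Under $Q_0$ the mean of $g$ is $H(U^j|Z)\le\rho$. By Cauchy–Schwarz, each minimum in $b$ has integral at most $\sqrt{3\rho/m}$. Together with (8),
$$Q_i(\iota_j\le i+2m)\ge(1-r_i-\dots-r_j)^+-\xi_i-O(\sqrt{\rho'/m}).\tag{9}$$

**Summation.** We have $\iota_w-\iota_j\le-\log Q_i(U_{j+1},\dots,U_w|U^j)$. This exceeds $w-j+m$ with probability at most $1/w$. Hence
$$Q_i(w-\iota_w\ge j-i-3m)\ge Q_i(\iota_j\le i+2m)-1/w.$$
Also $\mathbb E\iota_w=J(e_i)$ and $\mathbb E(\iota_w-w)^+\le1$. Summing tail probabilities gives
$$w-J(e_i)\ge\sum_{j\ge i}Q_i(\iota_j\le i+2m)-O(m).\tag{10}$$

Finally, let $s_j=r_1+\dots+r_j\in[0,\rho]$ for $0\le j\le w$. The function $f(x)=\#\{j:s_j\in[x,x+1]\}$ has integral $w+1$ and is supported on $[-1,\rho]$. So
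$$\sum_{i,j=0}^w(1-|s_i-s_j|)^+=\int f^2\ge\frac{(w+1)^2}{\rho+1}.$$
Removing the diagonal and halving bounds the sum of the main terms in (9). With (10), this proves the lemma. ∎

### H. Proof of Theorem 3

**Upper bound.** Take $w=\lceil\varepsilon^{-7/12}\rceil$, $m=\lceil\varepsilon^{-5/12}\rceil$, and a strategy attaining $I_w$. The record is equivalent to $(U,e)$, so $I_w=\mathbb EJ(e)$. Keeping only the patterns with at most one error,
$$w-I_w\ge(1-\varepsilon w)\Big[\rho+\varepsilon\sum_i\big(w-J(e_i)\big)\Big].$$
If $\rho\ge w\sqrt{2\varepsilon}$, the bracket is at least $w\sqrt{2\varepsilon}$. Otherwise $\rho'=O(\varepsilon^{-1/12})$, and by Lemma 7 the bracket is at least
$$\rho+\frac{\varepsilon w^2}{2(\rho+1)}-O(1)\ge w\sqrt{2\varepsilon}-O(1).$$
Thus $I_w\le w(1-\sqrt{2\varepsilon})+O(1)$, and Theorem 1 gives the upper bound.

**Lower bound.** Let $r$ be the even integer nearest to $\sqrt{2/\varepsilon}$. Put $k=\lceil\varepsilon^{-1/6}\rceil$, $\lambda=\lceil\log(1/\varepsilon)\rceil$ and $w=k(r+1)$. Use $k$ chunks. In each, the parties extend their copies of the path for $r$ alternating slots. Alice then sends the parity of those $r$ bits as she saw them.

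If Bob sees a mismatch, he sends zeros in his first $\lambda$ turns of the next chunk. Alice treats $\lambda$ zeros in these positions as a request for repair. In the next $2\lambda$ slots she sends the Hamming syndrome of her copy of the previous chunk. In the following $2\lambda$ slots Bob returns the position of the discrepancy, or reports that there is none. Both cut their copies back to the last even depth before the discrepancy, or to the end of that chunk if there is none. They then resume and ignore all later checks. In every case, each party keeps its copy consistent with its own input.

The common prefix of the two final copies is a prefix of $Z$ and is determined by the record. So $I_w$ is at least its expected length. Discard the following events:

- There are two or more errors. This has probability $O(\varepsilon^2w^2)$.
- An error falls in the first $2\lambda$ slots of a chunk. This has probability $O(\varepsilon k\lambda)$.
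- The error-free run contains an accidental request. This has probability at most $k2^{-\lambda}$.

Their total probability is $O(\varepsilon^{2/3})$. Outside them, a run without error reaches depth $kr$, and an error at position $i$ of a chunk costs at most $r-i+O(\lambda)$. Therefore
$$I_w\ge kr-\varepsilon k\big(r^2/2+O(r\lambda)\big)-O(w\varepsilon^{2/3})=w\big(1-\sqrt{2\varepsilon}-O(\varepsilon^{2/3})\big).$$
Theorem 1 now gives $C_I\ge1-\sqrt{2\varepsilon}-O(\varepsilon^{2/3}\log^4(1/\varepsilon))$. ∎

## V. Discussion

We asked how the interactive capacity can be calculated, and when it falls short of the Shannon capacity. Rateless rounds answer the first question: information about the path can be exchanged for agreed depth at polylogarithmic cost, and no strategy gains much more depth than that. As for the second, a strategy near the Shannon capacity must resolve the path one bit at a time. Only an erasure pair does this without loss, and a fixed schedule leaves only the noiseless pair.

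Several questions are not settled here.

1. *Numerical values.* The formula of Theorem 1 is not single-letter, and evaluating it by exhaustive search is impractical. The relative gap in Theorem 2(c) is about $4.8\times10^{-5}$ as $\varepsilon\to1/2$. We expect the true gap to be much larger.

2. *Other models of interaction.* Our upper bounds apply to every class of protocols that contains the alternating ones. When the order of speakers in the simulated protocol may depend on the conversation, the natural benchmark is $C/2$ [3], and we do not decide whether it is attained. Nor do we treat the model of [7], in which each party privately chooses whether to talk or listen.

3. *Common randomness and unknown noise.* The strategy uses common randomness freely and is tuned to a known channel. It would be interesting to reduce the former, and to find the counterpart of Theorem 3 for the individual noise sequences of [1].

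## Appendix

### A. Bounds for a single bit

**Lemma 8.** Let a bit $B$ with prior $p$ determine, possibly at random, the input to a BSC with output $O$. Let $G^h$ and $G^q$ be the expected decreases of $h(p)$ and $q(p)=4p(1-p)$ on observing $O$. Then
$$G^q\ge(1-2\varepsilon)^2\big(1-3(1-G^h/C)\big).$$

*Proof.* Take $O\in\{\pm1\}$. Put $\mu=1-2\varepsilon$, $\mu_b=\mathbb E[O|B=b]\in[-\mu,\mu]$ and $\bar\mu=\mathbb EO$. Let $\sigma=\operatorname{Var}(\mu_B)/\mu^2$, so that $\sigma\le4p(1-p)$.

Write $c(x)=1-h((1+x)/2)$. Its power series shows that $c(x)/x^2$ increases from $1/(2\ln2)$ to 1 as $|x|$ goes from 0 to 1. Since $C=c(\mu)$ and $G^h=\mathbb Ec(\mu_B)-c(\bar\mu)$,
$$1-\frac{G^h}C\ge1-\frac{\mathbb E\mu_B^2}{\mu^2}+\frac{\bar\mu^2}{2\mu^2\ln2}\ge\frac{1-\sigma}{2\ln2}.$$
As $B$ and $O$ are both binary,
$$G^q=4\operatorname{Var}(\mathbb E[B|O])=\frac{4p(1-p)\operatorname{Var}(\mu_B)}{\operatorname{Var}(O)}\ge\mu^2\sigma^2\ge\mu^2\big(1-2(1-\sigma)\big).$$
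Finally, $4\ln2<3$. ∎

**Lemma 9.** Let a binary-input channel have distinct rows $R_0,R_1$. Give input 1 a prior $p\in(1/2,1)$, and let $R$ be the output law. If the posterior $p'$ always lies in $[0,p]\cup\{1\}$, then $D(R_0\|R)>D(R_1\|R)$.

*Proof.* Let $f(x)=x\ln x-x+1$ and $a=f(0)-f(2)>0$. In nats, the difference of the divergences is the mean of
$$f\Big(\frac{1-p'}{1-p}\Big)-f\Big(\frac{p'}p\Big).$$
The posterior has mean $p$ and is not constant, so $t=\Pr(p'=1)>0$. When $p'=1$, the expression is at least $a$.

Otherwise put $x=1-p'/p\in[0,1]$. The expression is then at least $f(1+x)-f(1-x)$. This function is concave in $x$, so it is at least $-ax$. Since $\mathbb E[x;\,p'\ne1]=t(1/p-1)<t$, the mean is positive. ∎

### B. Inputs consistent with different paths

**Lemma 10.** Let $z,z'$ be leaves of a tree of depth $n$, with common prefix of length $\ell$. Under a law $\mathbb P_0$, let $X$ and $Y$ be independent and uniform subject to consistency with $z$ and $z'$ respectively. Let $\mathbb P$ be any other law of the inputs. Then, for every distribution $Q$ on leaves,
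$$\mathbb E_{\mathbb P}\big(\log(2^nQ(Z))-\ell\big)^+\le3D(\mathbb P\|\mathbb P_0)+c_0,$$
where $c_0$ is an absolute constant.

*Proof.* Call Alice's nodes on $z$ and Bob's nodes on $z'$ *forced*. If $Z$ visits $S$ forced nodes, then $\mathbb P_0(Z)=2^{S-n}$.

Below depth $\ell$, the path follows at most one of $z$ and $z'$. Under $\mathbb P_0$ it leaves that path with probability $1/2$ at every second node. So $\mathbb P_0(S-\ell>j)\le2^{-j}$. Hölder's inequality gives
$$\mathbb E_0\big(2^{n-\ell}Q(Z)\big)^{1/3}=\mathbb E_0\Big[\Big(\frac{Q(Z)}{\mathbb P_0(Z)}\Big)^{1/3}2^{(S-\ell)/3}\Big]\le\big(\mathbb E_02^{(S-\ell)/2}\big)^{2/3}=O(1).$$
Apply the change of measure inequality to one third of the positive part in the statement. ∎

## References

[1] K. Eswaran, A. D. Sarwate, A. Sahai and M. Gastpar, "Zero-rate feedback can achieve the empirical capacity," *IEEE Trans. Inf. Theory*, vol. 56, 2010.

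[2] L. J. Schulman, "Communication on noisy channels: A coding theorem for computation," *Proc. FOCS*, 1992; and "Coding for interactive communication," *IEEE Trans. Inf. Theory*, vol. 42, 1996.

[3] A. Ben-Yishai, Y.-H. Kim, O. Ordentlich and O. Shayevitz, "A lower bound on the essential interactive capacity of binary memoryless symmetric channels," arXiv:1908.07367.

[4] M. Aggarwal and M. Mukherjee, "Improved bounds on the interactive capacity via error pattern analysis," arXiv:2401.15355.

[5] G. Kol and R. Raz, "Interactive channel capacity," *Proc. STOC*, 2013.

[6] K. Efremenko, G. Kol, D. Paramonov and R. R. Saxena, "The rate of interactive codes is bounded away from 1," *Proc. STOC*, 2023.

[7] B. Haeupler, "Interactive channel capacity revisited," *Proc. FOCS*, 2014; arXiv:1408.1467.

[8] R. Gelles and B. Haeupler, "Capacity of interactive communication over erasure channels and channels with feedback," *SIAM J. Comput.*, vol. 46, 2017.

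[9] A. Ben-Yishai, Y.-H. Kim, R. Oshman and O. Shayevitz, "On the interactive capacity of finite-state protocols," arXiv:2001.00499.

[10] B. Haeupler and A. Velingker, "Bridging the capacity gap between interactive and one-way communication," *Proc. SODA*, 2017.

[11] B. Barak, M. Braverman, X. Chen and A. Rao, "How to compress interactive communication," *Proc. STOC*, 2010.

[12] Z. Bar-Yossef, T. S. Jayram, R. Kumar and D. Sivakumar, "An information statistics approach to data stream and communication complexity," *J. Comput. Syst. Sci.*, vol. 68, 2004.

[13] J. Lin, "Divergence measures based on the Shannon entropy," *IEEE Trans. Inf. Theory*, vol. 37, 1991.
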